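\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\N}{\mathrm{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
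\newcommand{\ft}{\mathfrak{t}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Central zeros of CM $L$-functions in arithmetic progressions of the weight}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 11F67, Secondary: 11G40, 11R42, 37A17}

\begin{abstract}
Let $\psi$ be a self-dual Hecke character of infinite order of an imaginary quadratic field. We prove that for a positive proportion of $n$ the function $L(s,\psi^n)$ vanishes at the centre to the least order allowed by its root number. The proportion is bounded below uniformly over all arithmetic progressions of $n$. For root number $-1$ this gives the simple zero predicted by Greenberg's conjecture for a positive proportion of the weights in a CM family. For the character of a CM elliptic curve over $\mathbb Q$, more than $4/9$ of the powers with root number $-1$ have a simple central zero. All results are unconditional.
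\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the order of vanishing, at the central point, of the $L$-functions attached to the powers of a Hecke character. Fix an imaginary quadratic field $F\subset\mathbb C$, with discriminant $-D$ and ring of integers $\cO$. Our characters are unitary and primitive, and a product of characters means the primitive character inducing it. A character $\psi$ of conductor $\ff$ has \emph{frequency} $\ell=\ell(\psi)\in\Z$ if $\psi((\alpha))=(\alpha/|\alpha|)^{\ell}$ for $\alpha\equiv1\bmod\ff$. It is \emph{self-dual} if $\psi(\bar\fa)=\overline{\psi(\fa)}$ for all ideals $\fa$. If $\psi$ is self-dual and $\ell>0$, then $L(s,\psi)$ belongs to a CM newform of weight $\ell+1$ and level $B=D\,\N\ff$, and
$$
\Lambda(s,\psi):=\Big(\frac{\sqrt B}{2\pi}\Big)^s\,\Gamma\Big(s+\frac\ell2\Big)L(s,\psi)=(-1)^j\Lambda(1-s,\psi)
$$
with $j=j(\psi)\in\{0,1\}$. The order of vanishing is minimal precisely when the real number
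$$
\cL(\psi):=L^{(j)}(\tfrac12,\psi)
$$
is non-zero. We consider three questions.
\begin{enumerate}
\item Is $\cL(\psi^n)\neq0$ for a positive proportion of $n$, in particular of those with $j=1$?
\item Can the exceptions fill up almost all of an arithmetic progression?
\item Do the moments of $\cL(\psi^n)$ change when $n$ is restricted to a progression?
\end{enumerate}
The answers are yes, no, and only through the Euler factors at ramified primes and the root number. We take the last question first.

\subsection{Mean value estimates}
Let $\cX$ be the group of characters of conductor $\cO$ and integral frequency. They are all self-dual, and take the values $\pm1$ at the ramified primes of $F$. Let $\cX_0$ be the subgroup on which these values are all $1$. A \emph{complete family} is a coset $\cF=\psi_0\cX_0$ with $\psi_0$ self-dual. Its members share a conductor $\ff=\bar\ff$. Those of positive frequency also share $j$, because twisting by $\xi\in\cX$ multiplies the root number by $\xi(\ff)$ (see \cite[\S3.8]{IK}). A \emph{subfamily} $\cG\subset\cF$ is a coset of an infinite subgroup of $\cX_0$. Such a subgroup has finite index.

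Fix a smooth $\Phi\geq0$, supported in $[1,2]$ and not identically zero, and write
$$
\langle Y\rangle_{\cG}=\sum_{\psi\in\cG}\Phi\Big(\frac\ell K\Big)Y(\psi)\Big/\sum_{\psi\in\cG}\Phi\Big(\frac\ell K\Big).
$$
Let $\cP$ be the set of integral ideals coprime to $B$ and divisible by no rational prime.

\begin{theorem}\label{thm:sub}
For each complete family $\cF$ there is $\delta>0$ with the following property. For every subfamily $\cG$, for $k=1,2$, and for $\fq\in\cP$ with $\N\fq\leq K^{1/25}$,
$$
\langle\psi(\fq)\cL^k\rangle_{\cG}=\langle\psi(\fq)\cL^k\rangle_{\cF}+O_{\cG,\Phi}(K^{-\delta}).
$$
\end{theorem}

The exponent $\delta$ does not depend on $\cG$. The implied constant is ineffective, as it comes from Roth's theorem.

Next we insert a mollifier. Let $f\in C_c^\infty(\R)$ be real and vanish on $[\Delta,\infty)$, and put
$$
M(\psi)=\sum_{\fm\in\cP}\frac{\lambda(\fm)\psi(\fm)}{\sqrt{\N\fm}},\qquad
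\lambda(\fm)=\mu(\fm)f\Big(\frac{\log\N\fm}{\log K}\Big)\prod_{\fp\mid\fm}\Big(1+\frac1{\N\fp}\Big)^{-1}.
$$
Then $M(\psi)$ is real. Set $\nu=1$ if the frequencies in $\cF$ are odd and $j=0$, and $\nu=2$ otherwise. Put $I(f)=\int_0^\Delta(1+x)^{\nu-1}f''(x)\,dx$.

\begin{theorem}\label{thm:moll}
Let $0<\Delta<25/114$. There is a real $C_{\cF}\neq0$ such that, as $K\to\infty$,
\begin{align*}
\langle\cL M\rangle_{\cF}&=C_{\cF}(\log K)^{\nu-2}\big(I(f)+o(1)\big),\\
\langle\cL^2M^2\rangle_{\cF}&=C_{\cF}^2(\log K)^{2\nu-4}\Big(I(f)^2+\frac1{2\nu-1}\int_0^\Delta f''(x)^2dx+o(1)\Big).
\end{align*}
If $\Delta\leq\min(\delta/2,1/50)$, the same formulas hold for every subfamily of $\cF$.
\end{theorem}

\subsection{Non-vanishing results}
Greenberg \cite{Gr94} conjectured that, with finitely many exceptions, the self-dual $L$-functions in a Hida family vanish at the centre to order $0$ or $1$. The powers $\psi^n$, with $n$ in a progression, give the basic examples with complex multiplication. For odd frequency and root number $+1$ the conjecture was proved in this setting by Greenberg \cite{Gr83,Gr85}. For root number $-1$ there are theorems in other aspects: Rohrlich \cite{Ro} treated anticyclotomic twists of fixed weight, and Miller and Yang \cite{MY} treated canonical characters of varying fields. When the weight grows, the complex derivative is not controlled by $p$-adic interpolation, and different weights are not Galois conjugate. We know of no earlier result giving a positive proportion of simple zeros in this case. Our main theorem provides one.

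\begin{theorem}\label{thm:main}
Let $\psi$ be a self-dual Hecke character of $F$ of positive frequency. There is $c(\psi)>0$ such that for all integers $r\geq1$ and $a$,
$$
\liminf_{x\to\infty}\ \frac rx\,\#\big\{1\leq n\leq x:\ n\equiv a\bmod r,\ \operatorname{ord}_{s=1/2}L(s,\psi^n)=j(\psi^n)\big\}\geq c(\psi).
$$
\end{theorem}

In particular the proportion does not deteriorate as $n$ is confined to smaller and smaller $p$-adic discs. We do not prove that the exceptions are finite in number, and for root number $-1$ that assertion remains open. Our $c(\psi)$ is not explicit, but for complete families we can give a value.

\begin{theorem}\label{thm:full}
Let $\cF$ be a complete family with $\nu=2$. Among the $\psi\in\cF$ with $0<\ell\leq K$, the proportion with $\cL(\psi)\neq0$ is at least $1-(114/139)^3+o(1)=0.448\ldots+o(1)$.
\end{theorem}

\begin{corollary}\label{cor}
Let $\psi_E$ be the unitary Hecke character of a CM elliptic curve $E/\mathbb Q$. Then $L(s,\psi_E^n)$ has a simple zero at $s=\tfrac12$ for more than $4/9$ of the $n$ for which its root number is $-1$. Also, for any imaginary quadratic field, $L(\tfrac12,\xi)\neq0$ for more than $4/9$ of the $\xi\in\cX$, ordered by frequency.
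\end{corollary}

The elements of $\cX$ are Hecke's angular characters. For fields of class number one, the one-level densities of Waxman \cite{Wa} and Holm \cite{Ho} give the proportion $3/4$ on the Generalized Riemann Hypothesis. For the same fields Gao \cite{Ga} recently evaluated the first two moments without a mollifier, which leaves a logarithmic loss in the proportion. The expression $1-(1+\Delta)^{-3}$ behind Theorem \ref{thm:full} is familiar from the work of Soundararajan \cite{So} and of Kowalski, Michel and VanderKam \cite{KMV}.

\subsection{Technical propositions}
In the three propositions below $\Phi$ is any smooth complex function supported in $[1,2]$. Implied constants may depend on $\cF$, on a small $\eps>0$ and on a large $A$. They depend on each test function only through a factor equal to its $C^d$ norm, for some $d$. We write
$$
\Theta(\theta)=\sum_{\ell\in\Z}\Phi(\ell/K)e^{i\ell\theta}.
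$$
By Poisson summation,
\begin{equation}\label{theta}
\Theta^{(k)}(\theta)\ll_k K^{1+k}(1+K|\theta|)^{-A}\qquad(|\theta|\leq\pi).
\end{equation}

The Dirichlet character $\chi(n)=\psi_0((n))$, $n>0$, taken modulo $B$, is trivial at split primes and has parity $(-1)^\ell$. So it is principal if $\ell$ is even, and is induced by the character of $F$ if $\ell$ is odd. In the first case $j=0$, by \cite{FQ}. For $\psi\in\cF$ we have
\begin{equation}\label{factor}
L(s,\psi)=Z(s)\sum_{\fa\in\cP}\frac{\psi(\fa)}{\N\fa^{s}},\qquad Z(s)=L(2s,\chi)\prod_{\fp\mid D}\Big(1-\frac{\psi_0(\fp)}{\N\fp^{s}}\Big)^{-1}.
\end{equation}
Put
$$
G(s)=\frac{2Z(\frac12+s)e^{s^2}}{s^{1+j}},\qquad
\gamma_\ell(s)=\Big(\frac{\sqrt B}{2\pi}\Big)^s\frac{\Gamma(s+\frac{\ell+1}2)}{\Gamma(\frac{\ell+1}2)},\qquad
R_\ell(x)=\operatorname*{Res}_{s=0}\frac{G(s)\gamma_\ell(s)}{x^{s}}.
$$
The only pole of $G$ in $\re s\geq-\tfrac14$ is at $0$, and its order is $\nu$.

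An ideal $\fd\in\cP$ of norm $m$ has the form $\Z m+\Z(b+i\sqrt D)/2$ with $b^2\equiv-D\bmod 4m$. Since $(m,B)=1$, we may require $b\equiv D\bmod 2B$. Then $x_{\fd}=b/(2mB)$ is well defined modulo $1$. Our first proposition evaluates the first moment with a twist of any size.

\begin{prop}\label{prop:first}
For $\fd\in\cP$ of norm $m$,
$$
\sqrt m\sum_{\psi\in\cF}\Phi\Big(\frac\ell K\Big)\psi(\fd)\cL(\psi)=\sum_{\psi\in\cF}\Phi\Big(\frac\ell K\Big)R_\ell(m)+\cE_\Phi(\fd)+O(K^{3/4}\log2m),
$$
where
$$
\cE_\Phi(\fd)=\sum_\pm\frac1{2\pi i}\oint_{|a|=\eps}m^a\sum_{n\neq0}c_\pm(a,n,m)\,e(nx_{\fd})\,J_\pm\Big(a,\frac nm\Big)\frac{da}{a^{1+j}}.
$$
Here $c_\pm(a,n,m)\ll|n|^{3\eps}$ is independent of $\Phi$ and depends on $m$ only modulo $B$. The functions $J_\pm$ are linear in $\Phi$, are independent of $\fd$, and satisfy
\begin{equation}\label{Jbound}
(y\partial_y)^kJ_\pm(a,y)\ll_k K|y|^{-2\eps}(1+K|y|)^{-A}.
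\end{equation}
\end{prop}

Thus $\cE_\Phi(\fd)\ll m^2$ always, and $\cE_\Phi(\fd)\ll K^{-A}$ if $m\leq\sqrt K$. For larger $m$ we need cancellation in Weyl sums over roots of a quadratic congruence.

\begin{prop}\label{prop:weyl}
Let $Q,X\geq1$ and $\frac12\leq H\leq X$. Let $U(x,y)$ be smooth on $[1,2]\times\R$ and vanish unless $\frac12\leq y\leq2$. For any complex numbers $a_n$ and any $m_0$ coprime to $B$,
\begin{multline*}
\sum_{\substack{\fn\in\cP\\Q\leq\N\fn<2Q}}\bigg|\sum_{H<n\leq2H}a_n\sum_{\substack{\fd\in\cP,\ \fn\mid\fd\\\N\fd\equiv m_0\ (B)}}U\Big(\frac nH,\frac{\N\fd}X\Big)e(\pm nx_{\fd})\bigg|\\
\ll(QX)^{\eps}QX^{1/2}\Big(1+\frac HQ\Big)^{1/2}\Big(1+\frac X{HQ}\Big)^{7/64}\Big(\sum_n|a_n|^2\Big)^{1/2}.
\end{multline*}
\end{prop}

Passing to a subfamily leads instead to pairs of lattice points separated by a prescribed angle. For an integral ideal $\fb$ coprime to $B$, let $\Lambda_{\fb}$ be the set of primitive vectors of the lattice $\fb$ which are $\equiv1\bmod B$.

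\begin{prop}\label{prop:pairs}
Fix $\fb_1,\fb_2$. There is $\eta>0$ with the following property. Suppose that $\phi\in\R$ satisfies
\begin{equation}\label{minor}
|\im(e^{i\phi}\beta)|\geq K^{-1/2}|\beta|\qquad\text{for all }\beta\in\cO\text{ with }|\beta|\leq K^{1/10}.
\end{equation}
Let $V_1,V_2$ be smooth and supported in $[\frac12,2]$, and let $1\leq R_1,R_2\leq K^{1/2+\eta}$. Then, uniformly in $\phi,R_1,R_2$,
$$
\sum_{\alpha_1\in\Lambda_{\fb_1}}\sum_{\alpha_2\in\Lambda_{\fb_2}}V_1\Big(\frac{|\alpha_1|}{R_1}\Big)V_2\Big(\frac{|\alpha_2|}{R_2}\Big)\Theta(\phi+\arg\alpha_1-\arg\alpha_2)\ll R_1R_2K^{1-\eta/2}.
$$
\end{prop}

The main input here is the effective equidistribution theorem of Lindenstrauss, Mohammadi and Wang \cite{LMW}.

Section 2 contains two lemmas used throughout. The theorems are derived from the propositions in Sections 3 to 5, and the propositions are proved in Sections 6 to 8.

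\section{Two lemmas}
All prime factors of an ideal in $\cP$ are split. Write $\fa*\fa'$ for the ideal obtained from $\fa\fa'$ by removing its largest rational integer factor. This makes $\cP$ a free abelian group, with one generator for each split $p\nmid B$ and with inverse $\fa\mapsto\bar\fa$. Each $\psi\in\cF$ is a character of this group. Below, $\fr$ runs over the products of distinct ramified primes of $F$.

\begin{lemma}\label{lem:orth}
There are functions $\omega_{\fr}$ on $\cO/B\cO$, supported on $\fr$, such that for every $\ell\in\Z$ and every non-zero integral ideal $\fc$,
$$
\sum_{\psi\in\cF,\ \ell(\psi)=\ell}\psi(\fc)=\sum_{\fr}\sum_{(\beta)=\fr\fc}\omega_{\fr}(\beta)e^{i\ell\arg\beta}.
$$
Moreover $\omega_{\fr}(m\beta)=\omega_{\fr}(\beta)$ if $m$ is the norm of an ideal in $\cP$.
\end{lemma}
\begin{proof}
Let $F$ have class number $h_F$, $w_F$ units and $t$ ramified primes. The indicator function of $\cX_0$ in $\cX$ is $2^{-t}\sum_{\fr}\xi(\fr)$. The sum of $\xi(\fr\fc)$ over the $\xi\in\cX$ of frequency $k$ is $(h_F/w_F)\sum_{(\beta)=\fr\fc}e^{ik\arg\beta}$, for every $k\in\Z$. This gives the formula, with
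$$
\omega_{\fr}(\beta)=\frac{h_F}{2^tw_F}\,\psi_0(\beta\fr^{-1})e^{-i\ell(\psi_0)\arg\beta}\qquad(0\neq\beta\in\fr).
$$
If $\beta'\equiv\beta\bmod\fr\ff$ and $\beta\fr^{-1}$ is coprime to $\ff$, then $\beta'/\beta$ is multiplicatively congruent to $1$ modulo $\ff$. So $\omega_{\fr}$ is periodic modulo $\fr\ff$, which divides $B$. The last claim holds because $\psi_0(\fd\bar\fd)=1$ for $\fd\in\cP$.
\end{proof}

If $\fd\in\cP$ and $\fd\neq\cO$, a generator $\beta$ of $\fr\fd$ is not real, so $|\arg\beta|\gg\N\fd^{-1/2}$. Hence, by \eqref{theta},
\begin{equation}\label{diag}
\sum_{\psi\in\cF}\Phi(\ell/K)\psi(\fd)\ll K^{-A}\qquad(\fd\in\cP,\ 1<\N\fd\leq K^{3/2}).
\end{equation}

\begin{lemma}\label{lem:afe}
For $\psi\in\cF$ with $\ell>0$,
$$
\cL(\psi)=\sum_{\fa\in\cP}\frac{\psi(\fa)}{\sqrt{\N\fa}}W_\ell(\N\fa),\qquad W_\ell(x)=\frac1{2\pi i}\int_{(3)}G(s)\gamma_\ell(s)x^{-s}ds.
$$
We have $W_\ell(x)\ll(\ell/x)^A$ and $W_\ell(x)=R_\ell(x)+O((x/\ell)^{1/4})$. For $-\frac14\leq\re s\leq A$, the function $\Phi_s(y)=\Phi(y)K^{-s}\gamma_{Ky}(s)$ has $C^d$ norm $\ll_d(1+|s|)^d$.
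\end{lemma}
\begin{proof}
Integrate $\Lambda(\frac12+s,\psi)e^{s^2}s^{-1-j}$ over $\re s=3$, move to $\re s=-3$, and use the functional equation and \eqref{factor}. For real $x\geq1$ we have $|\Gamma(x+s)|\leq\Gamma(x+\re s)\ll x^{\re s}\Gamma(x)$. Also the $k$-th derivative in $x$ of $\log(\Gamma(x+s)/\Gamma(x))$ is $\ll_k|s|x^{-k}$. This proves the claim about $\Phi_s$. The claims about $W_\ell$ follow on moving the contour.
\end{proof}

Since $G$ decays rapidly on vertical lines, powers of $1+|s|$ do not affect any integral below, and we suppress them.

\section{Proof of Theorem \ref{thm:sub}}
Let $\cG=\psi_1\mathcal Y$, and detect $\psi/\psi_1\in\mathcal Y$ with the characters $\vartheta$ of $\cX_0/\mathcal Y$. The trivial character gives the average over $\cF$, since $[\cX_0:\mathcal Y]\sum_{\cG}\Phi(\ell/K)=\sum_{\cF}\Phi(\ell/K)+O(K^{-A})$ by Poisson summation. It suffices to show, for $\vartheta\neq1$, that
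\begin{equation}\label{goal}
\sum_{\psi\in\cF}\Phi(\ell/K)\vartheta(\psi/\psi_1)\psi(\fq)\cL(\psi)^k\ll_{\vartheta}K^{1-\delta}.
\end{equation}

Extend $\vartheta$ to $\cX$; the extension has finite order. On the characters of the class group it is evaluation at some integral ideal $\ft$ coprime to $B$. Therefore
$$
\vartheta(\xi)=\xi(\ft)e^{-i\ell(\xi)\phi_0}\qquad(\xi\in\cX)
$$
for some real $\phi_0$. The number $e^{i\phi_0}$ is algebraic, because the values of $\vartheta$ and $\xi$ are.

We claim that $e^{-i\phi_0}\beta\notin\R$ for $0\neq\beta\in\cO$. Otherwise $\vartheta(\xi)=\xi(\fc)$ with $\fc=\bar\beta\ft$. Some power of $\fc$ is then killed by every $\xi\in\cX$, and so is generated by a rational integer. This forces $\fc=\bar\fc$, and then $\vartheta$ is trivial on $\cX_0$, a contradiction. Thus $\im(e^{-i\phi_0}\beta)$ is a linear form on $\cO$ with algebraic coefficients that are linearly independent over $\mathbb Q$. As in Greenberg's treatment of the first moment \cite{Gr83}, we apply Roth's theorem, which gives
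\begin{equation}\label{roth}
|\im(e^{-i\phi_0}\beta)|\gg_{\vartheta}|\beta|^{-2}\qquad(0\neq\beta\in\cO).
\end{equation}

Let $\fb$ run over fixed integral representatives of the ray classes modulo $B$. Since $B\geq3$, each $\fa\in\cP$ is uniquely of the form $\alpha\fb^{-1}$ with $\alpha\in\Lambda_{\fb}$. So
$$
\cL(\psi)=\sum_{\fb}\psi(\bar\fb)\sqrt{\N\fb}\sum_{\alpha\in\Lambda_{\fb}}\frac{e^{i\ell\arg\alpha}}{|\alpha|}W_\ell\Big(\frac{|\alpha|^2}{\N\fb}\Big).
$$
Take $k=2$ and insert this into $\cL^2=\cL\overline{\cL}$. By Lemma \ref{lem:orth}, the sum of $\psi(\ft\fq\bar\fb_1\fb_2)$ over the $\psi\in\cF$ of frequency $\ell$ is a sum of $O(1)$ terms $c_\mu e^{i\ell\arg\mu}$. Here $c_\mu\ll1$, and $0\ne\mu\in\cO$ satisfies $|\mu|\ll_\vartheta K^{1/50}$.

Split $|\alpha_1|$ and $|\alpha_2|$ by smooth dyadic partitions of unity. By Lemma \ref{lem:afe} we may discard the pieces with some $R_i>K^{1/2+\eta}$, where $\eta$ is admissible in Proposition \ref{prop:pairs} for all pairs $\fb_1,\fb_2$. In the other pieces, write both factors $W_\ell$ as integrals on $\re s=\eps$. The left side of \eqref{goal} is then bounded by an integral, of total weight $K^{O(\eps)}$, of sums as in Proposition \ref{prop:pairs} divided by $R_1R_2$, with $\phi=\arg\mu-\phi_0$.

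If $0<|\beta|\leq K^{1/10}$, then \eqref{roth} gives $|\im(e^{i\phi}\beta)|/|\beta|\gg_\vartheta|\mu\beta|^{-3}\gg_\vartheta K^{-9/25}$. So \eqref{minor} holds for large $K$, and \eqref{goal} follows with $\delta=\eta/3$. For $k=1$ argue in the same way with $\fb_2=\cO$, $R_2=1$ and $V_2(1)=1$, so that only $\alpha_2=1$ occurs. \qed

\section{Proof of Theorem \ref{thm:moll}}
We can write
$$
M(\psi)^2=\sum_{\fq\in\cP,\ \N\fq\leq K^{2\Delta}}\frac{c(\fq)\psi(\fq)}{\sqrt{\N\fq}},\qquad c(\fq)\ll K^\eps.
$$
If $\Delta\leq1/50$, Theorem \ref{thm:sub} shows that replacing $\cF$ by $\cG$ changes either moment by $O(K^{\Delta-\delta+\eps})$. So we need only treat $\cF$. Define
$$
T_1(\ell)=\sum_{\fm\in\cP}\frac{\lambda(\fm)R_\ell(\N\fm)}{\N\fm},\qquad
T_2(\ell)=\sum_{\fa,\fm_1,\fm_2\in\cP}\frac{\lambda(\fm_1)\lambda(\fm_2)W_\ell(\N\fa)R_\ell(m)}{\sqrt{m\,\N(\fa\fm_1\fm_2)}},
$$
where $m=\N(\fa*\fm_1*\fm_2)$. The theorem follows from the next two lemmas.

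\begin{lemma}
If $\Delta<25/114$, there is $\delta'>0$ such that $\langle\cL^kM^k\rangle_{\cF}=\langle T_k(\ell)\rangle_{\cF}+O(K^{-\delta'})$ for $k=1,2$.
\end{lemma}
\begin{proof}
For $k=1$ this is immediate from Proposition \ref{prop:first}. Let $k=2$. If $\fd=\fa*\fq$ has norm $m$, then $\N\fa=m\,\N\fq/\N(\gcd(\fd,\fq))^2$. Lemma \ref{lem:afe} and M\"obius inversion therefore give
$$
\cL(\psi)M(\psi)^2=\frac1{2\pi i}\int_{(3)}G(s)\gamma_\ell(s)\sum_{\N\fn\leq K^{2\Delta}}c_s(\fn)\sum_{\fd\in\cP,\ \fn\mid\fd}\frac{\psi(\fd)}{m^{1/2+s}}\,ds,
$$
where $\fn\in\cP$ and, for $\re s\geq0$,
$$
c_s(\fn)=\N\fn^{1+2s}\prod_{\fp\mid\fn}(1-\N\fp^{-1-2s})\sum_{\fn\mid\fq}\frac{c(\fq)}{\N\fq^{1+s}}\ll K^{2\eps}\N\fn^{\re s}.
$$
Multiply by $\Phi(\ell/K)\cL(\psi)$, sum over $\cF$, and apply Proposition \ref{prop:first} with the test function $\Phi_s$. Each of the three resulting terms is holomorphic in $s$. The first gives $\sum_{\cF}\Phi(\ell/K)T_2(\ell)$. The third gives $O(K^{3/4+O(\eps)})$, on moving to $\re s=\eps$.

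We split the second term dyadically into pieces
$$
\frac1{2\pi i}\int_{(3)}G(s)K^s\sum_{Q\leq\N\fn<2Q}c_s(\fn)\sum_{\fn\mid\fd}\frac{V(m/X)}{m^{1+s}}\cE_{\Phi_s}(\fd)\,ds,
$$
with $1\leq Q\leq K^{2\Delta}$, $X\geq1$, and $V$ smooth and supported in $[\frac12,2]$. Moving to $\re s=A$ bounds such a piece by $K^{2\eps}QX^2(KQ/X)^A$. So those with $X>K^{1+\eps}Q$ are negligible.

In the other pieces move to $\re s=\eps$. Fix $m$ modulo $B$, and split the sum over $n$ in $\cE_{\Phi_s}$ into ranges $H<\pm n\leq2H$. By \eqref{Jbound} we may assume $Y:=X/H\geq K^{1-\eps}$. Then $H\leq K^{2\eps}Q$ and $Y\geq Q$. By \eqref{Jbound} and Proposition \ref{prop:weyl}, each range contributes
$$
\ll\frac{K^{1+O(\eps)}}X\,Q\,(XH)^{1/2}\Big(\frac YQ\Big)^{7/64}=K^{1+O(\eps)}\frac{Q^{57/64}}{Y^{25/64}}\ll K^{1+(114\Delta-25)/64+O(\eps)}.
$$
This is a power saving when $\Delta<25/114$.
\end{proof}

\begin{lemma}
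Uniformly for $K\leq\ell\leq2K$, the quantities $T_1(\ell)$ and $T_2(\ell)$ are given by the right-hand sides in Theorem \ref{thm:moll}.
\end{lemma}
\begin{proof}
Put $\sL=\log K$. Following the treatment of sieve weights in \cite{Po}, write $f(x)=\int_{\R}\varphi(t)e^{-(1+it)x}dt$ with $\varphi$ a Schwartz function. Let $u=(1+it)/\sL$ and $v=(1+it')/\sL$, and let $w$ run over the circle $|w|=1/(2\sL)$. Then
\begin{align*}
T_1&=\int\varphi(t)\oint G(w)\gamma_\ell(w)D_1(w,u)\frac{dw}{2\pi i}\,dt,\\
T_2&=\iint\varphi(t)\varphi(t')\oint\int_{(1/\sL)}G(s)G(w)\gamma_\ell(s)\gamma_\ell(w)D_2(s,w,u,v)\frac{ds}{2\pi i}\frac{dw}{2\pi i}\,dt\,dt'.
\end{align*}
Here $D_1,D_2$ are absolutely convergent products over the split $p\nmid B$. Their local factors are the means over $\theta$ of $P_p(w)M_p(u)$ and of $P_p(s)P_p(w)M_p(u)M_p(v)$, where
$$
P_p(s)=\sum_{k\in\Z}\frac{e^{ik\theta}}{p^{|k|(1/2+s)}},\qquad M_p(u)=1-\frac{2\cos\theta}{(1+1/p)p^{1/2+u}}.
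$$
Let $\zeta_*(z)=\prod_p(1-p^{-1-z})^{-2}$, over the same primes. It differs from $\zeta_F(1+z)$ by a factor bounded above and below on $\re z\geq-\frac14$. Let $r_*>0$ be its residue at $0$. Comparing the terms of order $1/p$ gives
$$
D_1=\frac{A_1(w,u)}{\zeta_*(w+u)},\qquad
D_2=\frac{A_2(s,w,u,v)\,\zeta_*(s+w)\zeta_*(u+v)}{\zeta_*(s+u)\zeta_*(s+v)\zeta_*(w+u)\zeta_*(w+v)}.
$$
The Euler products $A_1,A_2$ converge absolutely and are bounded when all real parts are at least $-\frac18$. Since $P_p(0)M_p(0)=(p-1)/(p+1)$ for every $\theta$, we have $A_1(0)>0$ and $A_2(0)=A_1(0)^2$. Write $G(s)\sim gs^{-\nu}$ as $s\to0$. Then $g$ is real, and we set $C_{\cF}=gA_1(0)/r_*$.

The inner integrals are $\ll\sL^{O(1)}$, so we may restrict to $|t|,|t'|\leq\sL^{1/2}$. In $T_2$ move $s$ to the curve $\re s=-c/\log(3+|\im s|)$, with $c>0$ small. By the classical zero-free region for $\zeta_F$, this curve contributes $O(\sL^{-A})$. The poles crossed are $s=0$ and $s=-w$, and we write their residues as an integral over $|s|=1/\sL$.

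Now multiply all four variables by $\sL$, so that $u=1+it$, $v=1+it'$, $|w|=\frac12$ and $|s|=1$. We have $\gamma_\ell(s/\sL)\to e^s$. By dominated convergence,
$$
\frac{T_1}{C_{\cF}\sL^{\nu-2}}\to\int\varphi(t)\operatorname*{Res}_{w=0}\frac{e^w(w+u)}{w^\nu}\,dt=\int\varphi(t)(u+\nu-1)\,dt=(\nu-1)f(0)-f'(0),
$$
and this equals $I(f)$. Similarly $T_2/(C_{\cF}^2\sL^{2\nu-4})\to\iint\varphi(t)\varphi(t')\mathcal R(u,v)\,dt\,dt'$, where
$$
\mathcal R(u,v)=\oint_{|w|=1/2}\oint_{|s|=1}\frac{e^{s+w}(s+u)(s+v)(w+u)(w+v)}{s^\nu w^\nu(s+w)(u+v)}\frac{ds}{2\pi i}\frac{dw}{2\pi i}.
$$
Use the identity $e^{s+w}/(s+w)=1/(s+w)+\int_0^1e^{\tau(s+w)}d\tau$. For $\nu=1$ the two parts contribute $uv$ and $u^2v^2/(u+v)$. For $\nu=2$ they contribute $1$ and $(u+v)^{-1}\int_0^1(\tau uv+u+v)^2d\tau$. In both cases
$$
\mathcal R(u,v)=(u+\nu-1)(v+\nu-1)+\frac{u^2v^2}{(2\nu-1)(u+v)}.
$$
Since $1/(u+v)=\int_0^\infty e^{-(u+v)x}dx$, the lemma follows.
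\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:full}}
Suppose that Theorem \ref{thm:moll} applies to $\cG$ and $\Delta$. By Cauchy's inequality,
$$
\langle\mathbf 1_{\cL\neq0}\rangle_{\cG}\geq\langle\cL M\rangle_{\cG}^2\big/\langle\cL^2M^2\rangle_{\cG}.
$$
Let $f''$ approach $(1+x)^{\nu-1}$ in $L^2[0,\Delta]$. Then $I(f)$ and $\int_0^\Delta f''^2$ both approach $((1+\Delta)^{2\nu-1}-1)/(2\nu-1)$. Hence
$$
\liminf_{K\to\infty}\,\langle\mathbf 1_{\cL\neq0}\rangle_{\cG}\geq1-(1+\Delta)^{1-2\nu}.
$$
Let $\Phi$ approach the indicator function of $[1,2]$, and sum over dyadic ranges. The same bound then holds for the proportion among $0<\ell\leq K$. Taking $\cG=\cF$ and $\Delta\to25/114$ proves Theorem \ref{thm:full}.

For Theorem \ref{thm:main}, choose $n_0\geq1$ with $\psi^{n_0}\in\cX_0$, and split the progression into classes modulo $rn_0$. The powers $\psi^n$ in one class form a subfamily of one of the complete families $\psi\cX_0,\dots,\psi^{n_0}\cX_0$. These families do not depend on $a$ or $r$. So a single $\Delta>0$ is admissible for all classes, and we may take $c(\psi)=\Delta/(1+\Delta)$. \qed

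\begin{proof}[Proof of Corollary \ref{cor}]
For $E/\mathbb Q$ the field $F$ has class number one. The character $\psi_E$ is self-dual of frequency $1$, and $\psi_E((\alpha))|\alpha|/\alpha$ is a unit of $F$ when $\alpha$ is coprime to the conductor. So $\psi_E^{w_F}$ generates $\cX$, and the powers of $\psi_E$ form a finite union of complete families. Apply Theorem \ref{thm:full} to those with $j=1$. For any $F$, the group $\cX$ is itself a finite union of complete families of even frequency, which gives the second claim.
\end{proof}

\section{Proof of Proposition \ref{prop:first}}
Put $\omega_a=\sum_{\fr}\N\fr^{1/2+a}\omega_{\fr}$. For $\re a>\frac12$, Lemma \ref{lem:orth} gives
\begin{equation}\label{lattice}
\sqrt m\sum_{\psi\in\cF}\Phi\Big(\frac\ell K\Big)\psi(\fd)L(\tfrac12+a,\psi)=m^{1+a}\sum_{0\neq\beta\in\fd}\frac{\omega_a(\beta)\Theta(\arg\beta)}{|\beta|^{1+2a}}.
\end{equation}
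Write $\beta=xm+h(b+i\sqrt D)/2$ with $x,h\in\Z$. By our choice of $b$ we have $\beta\equiv xm+h\tau_0\bmod B$, where $\tau_0=(D+i\sqrt D)/2$.

\subsection{Poisson summation along rows}
By the last assertion of Lemma \ref{lem:orth}, the row $h=0$ contributes $m^{-a}A_-(a)$ to \eqref{lattice}, with $A_-$ independent of $\fd$. For $\pm h>0$ apply Poisson summation to $x$, in classes modulo $B$. Put
$$
\hat\omega_a(h,l)=\frac1B\sum_{x\bmod B}\omega_a(x+h\tau_0)e\Big(\frac{lx}B\Big),\qquad g_\pm(v)=\frac{\Theta(\arg(v\pm i))}{(1+v^2)^{1/2+a}},
$$
$$
J_\pm(a,y)=\int_{\R}g_\pm(v)\,e\Big(\mp\frac{\sqrt D}{2B}yv\Big)dv.
$$
With $m\bar m\equiv1\bmod B$, row $h$ contributes
$$
m^a\Big(\frac{|h|\sqrt D}2\Big)^{-2a}\sum_{l\in\Z}\hat\omega_a(h,l\bar m)\,e(hlx_{\fd})\,J_\pm\Big(a,\frac{hl}m\Big).
$$
The terms with $l=0$ sum to $m^aA_+(a)$, with $A_+$ independent of $\fd$. The remaining terms sum to
$$
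\mathcal T(a,\fd)=m^a\sum_\pm\sum_{n\neq0}c_\pm(a,n,m)e(nx_{\fd})J_\pm\Big(a,\frac nm\Big),
$$
where
$$
c_\pm(a,n,m)=\sum_{hl=n,\ \pm h>0}\hat\omega_a(h,l\bar m)\Big(\frac{|h|\sqrt D}2\Big)^{-2a}.
$$
These coefficients have the stated properties.

We have $|\arg(v\pm i)|\gg(1+|v|)^{-1}$, and the $k$-th derivative of $\arg(v\pm i)$ is $\ll_k(1+|v|)^{-1-k}$ for $k\geq1$. So \eqref{theta} gives
$$
g_\pm^{(k)}(v)\ll_k K(K+|v|)^{-1-2\re a-k},
$$
locally uniformly in $a$. For $y\neq0$, integration by parts continues $J_\pm(a,y)$ to $\re a>-\frac14$, and bounds it by $K^{1-2\re a}(K|y|)^{-k}$ for each $k\geq1$. Hence $\mathcal T(a,\fd)$ is holomorphic there. If $|a|\leq\eps$ and $K|y|\leq1$, we integrate by parts once and use $\int g_\pm'=0$ to get
$$
J_\pm(a,y)\ll\frac K{|y|}\int_{\R}\frac{\min(1,|yv|)}{(K+|v|)^{2-2\eps}}dv\ll K|y|^{-2\eps}.
$$
The operator $y\partial_y$ replaces $g_\pm$ by $-(vg_\pm)'$, which obeys the same bounds. This proves \eqref{Jbound}.

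\subsection{The main term}
We do not need to compute $A_\pm$. Let $\cN(a,\fd)$ be the left side of \eqref{lattice} minus $\mathcal T(a,\fd)$. It is holomorphic in $\re a>-\frac14$, and equals $m^{-a}A_-(a)+m^aA_+(a)$ for $\re a>\frac12$. Fix a prime $\fp\in\cP$, of norm $p$. Eliminating $A_\pm$ gives
$$
\cN(a,\fd)=\frac{\sinh(a\log(p/m))}{\sinh(a\log p)}\,\cN(a,\cO)+\frac{\sinh(a\log m)}{\sinh(a\log p)}\,\cN(a,\fp).
$$
This identity continues along the real axis to $a=0$. Both quotients are even functions of $a$, and $j\leq1$. So $N(\fd):=\partial_a^j\cN(0,\fd)$ satisfies
\begin{equation}\label{linear}
N(\fd)=\frac{\log(p/m)}{\log p}N(\cO)+\frac{\log m}{\log p}N(\fp).
\end{equation}
By Cauchy's formula, $N(\fd)$ is the left side of Proposition \ref{prop:first} minus $\cE_\Phi(\fd)$.

For $\fd\in\{\cO,\fp\}$ the term $\cE_\Phi(\fd)$ is negligible, and we can evaluate the moment directly by Lemma \ref{lem:afe}. The terms with $\N\fa>K^{5/4}$ are negligible. By \eqref{diag}, applied with $\Phi_s$, so are all others except $\fa=\bar\fd$. For these two ideals we therefore have
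$$
N(\fd)=\sum_{\psi\in\cF}\Phi(\ell/K)R_\ell(m)+O(K^{3/4}).
$$
Finally $R_\ell(m)$ is a polynomial of degree at most one in $\log m$, so it obeys the same relation \eqref{linear}. The proposition follows. \qed

\section{Proof of Proposition \ref{prop:weyl}}
We express the Weyl sums through Poincar\'e series at Heegner points, as in the work of Bykovskii \cite{By} and of Duke, Friedlander and Iwaniec \cite{DFI}. We weaken the effect of exceptional eigenvalues by counting lattice points on average over the level. This device is taken from Grimmelt and Merikoski \cite{GM}, and is in the spirit of Sarnak and Xue \cite{SX}.

\subsection{Poincar\'e series}
Let $\fn\in\cP$ have norm $q$ and parameter $b_{\fn}$. Consider the positive forms $\mathsf f=mx^2-bxy+cy^2$ of discriminant $-D$ with
$$
q\mid m,\qquad b\equiv b_{\fn}\ (2q),\qquad m\equiv m_0\ (B),\qquad b\equiv D\ (2B).
$$
This set is stable under $\Gamma_0(q)\cap\pm\Gamma(B)$. It has $O(\tau(q))$ orbits. Indeed $\mathsf f=\mathsf f_0\circ\sigma$ with $\mathsf f_0$ reduced and $\sigma\in\SL(\Z)$. The coset $\sigma\Gamma_0(q)$ is determined by the first column of $\sigma$, viewed in $\mathbb P^1(\Z/q\Z)$. That column is a zero of $\mathsf f_0$, and there are at most $\tau(q)$ zeros because $(q,D)=1$.

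Attach to $\mathsf f$ the point $z=(b+i\sqrt D)/(2mB)$. In this coordinate the group becomes the subgroup $\Gamma$ of $\Gamma_0(qB^2)$ with diagonal entries $\equiv\pm1\bmod B$. The points $z$ modulo $1$ correspond bijectively to the ideals $\fd$ in our sum, and $\re z=x_{\fd}$. Let $P$ be the Poincar\'e series for $\Gamma$ at $\infty$ formed from the function
$$
x+iy\mapsto\sum_{H<n\leq2H}a_n\,U\Big(\frac nH,\frac{\sqrt D}{2BXy}\Big)e(\pm nx).
$$
It is smooth and compactly supported on $\Gamma\backslash\mathbb H$. The term of the proposition belonging to $\fn$ is at most $\sum_z|P(z)|$, where $z$ runs over representatives of the orbits.

Write $\int du$ for the spectral decomposition of $L^2(\Gamma\backslash\mathbb H)$, including Eisenstein series \cite{Iw}. Let $u$ have eigenvalue $\frac14+t_u^2$ and non-constant Fourier terms $\rho_u(n)\sqrt yK_{it_u}(2\pi|n|y)e(nx)$. We use the Kim--Sarnak bound $|\im t_u|\leq7/64$ \cite{Ki} and the spectral large sieve
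\begin{equation}\label{sieve}
\int_{|t_u|\leq T}e^{-\pi|t_u|}\Big|\sum_{H<n\leq2H}b_n\rho_u(\pm n)\Big|^2du\ll\Big(T^2+\frac{H^{1+\eps}}q\Big)\sum|b_n|^2\qquad(T\geq1).
\end{equation}
This is due to Deshouillers and Iwaniec \cite{DI}. We need the version with a nebentypus \cite[Proposition 4.7]{Dr}, applied at level $qB^2$ to each even character modulo $B$.

Unfolding gives $\langle P,u\rangle=X^{1/2}\sum_na_n\overline{\rho_u(\pm n)}\,\phi_u(n)$, where
$$
\phi_u(n)=\int_0^\infty U\Big(\frac nH,\frac{\sqrt D}{2By}\Big)K_{it_u}\Big(\frac{2\pi ny}X\Big)\frac{dy}{y^{3/2}}.
$$
Put $Y=X/H$. For real $n\in[H,2H]$ we have
$$
|\phi_u(n)|+H|\phi_u'(n)|\ll Y^{|\im t_u|+\eps}e^{-\pi|t_u|/2}(1+|t_u|)^{-A}.
$$
For $A=0$ this follows from the formula $K_{it}(2x)=\frac1{8\pi i}\int\Gamma(\frac{s+it}2)\Gamma(\frac{s-it}2)x^{-s}ds$ on the line $\re s=|\im t|+\eps$. For general $A$, first integrate by parts repeatedly using $((x\partial_x)^2-x^2)K_{it}(x)=-t^2K_{it}(x)$, noting that $n/X\leq2$. Partial summation in $n$ and \eqref{sieve} now give
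$$
\int|\langle P,u\rangle|^2(1+|t_u|)^4Y^{-2|\im t_u|}du\ll X^{1+3\eps}\Big(1+\frac HQ\Big)\sum|a_n|^2.
$$
Apply Cauchy's inequality to the spectral expansion of $P(z)$. We obtain
\begin{equation}\label{Pz}
|P(z)|^2\ll X^{1+3\eps}\Big(1+\frac HQ\Big)\Big(1+\frac YQ\Big)^{7/32}\mathcal K(z)\sum|a_n|^2,
\end{equation}
where
$$
\mathcal K(z)=\int|u(z)|^2\,Q^{2|\im t_u|}(1+|t_u|)^{-4}du.
$$

\subsection{The average over the level}
There are $\ll Q^{1+\eps}$ pairs $(\fn,z)$. By \eqref{Pz} and Cauchy's inequality, the proposition follows from the next lemma.

\begin{lemma}
We have $\sum_{\fn}\sum_z\mathcal K(z)\ll Q^{1+\eps}$.
\end{lemma}
\begin{proof}
Let $d$ be the hyperbolic distance. The indicator function of a disc of radius $r$ has Selberg transform $h_r(t)=\int_{d(i,w)\leq r}(\im w)^{1/2+it}d\mu(w)$. By Parseval's identity, $\int|h_r(t_u)u(z)|^2du$ is at most the sum over $\gamma\in\Gamma$ of the area common to the discs of radius $r$ about $z$ and $\gamma z$. Put $d_\gamma=d(z,\gamma z)$. The intersection is empty if $d_\gamma>2r$. Otherwise it lies in a disc about the midpoint whose radius $r'$ satisfies $\cosh r'=\cosh r/\cosh(d_\gamma/2)$. So its area is $\ll e^{r-d_\gamma/2}$.

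First take $r=1/(10T)$ with $T\geq1$. Then $|h_r(t)|\gg r^2$ for $|t|\leq T$, and hence $\int_{|t_u|\leq T}|u(z)|^2du\ll T^2\#\{\gamma:d_\gamma\leq1\}$. Next take $r=\log(12Q)$. The disc about $i$ contains the region $|x|\leq\frac12$, $2e^{-r}\leq y\leq3e^{-r}$. So $h_r(t)\gg Q^{1/2+|t|}$ for imaginary $t$ with $|t|\leq\frac12$. Combining the two choices,
$$
\mathcal K(z)\ll\sum_{\gamma\in\Gamma,\ d_\gamma\leq2\log(12Q)}e^{-d_\gamma/2}.
$$

Let $z$ belong to $\mathsf f=\mathsf f_0\circ\sigma$, and let $w_0\in\mathbb H$ be the root of $\mathsf f_0$. View $\gamma$ again as an element of $\Gamma_0(q)$, and put $g=\sigma\gamma\sigma^{-1}\in\SL(\Z)$. Then $d_\gamma=d(w_0,gw_0)$. The $g$ which fix $w_0$ contribute $O(1)$ for each pair $(\fn,z)$.

For any other $g$, the forms $\mathsf f_0$ and $\mathsf f_0\circ g$ have a non-zero resultant of size $\ll Q^{O(1)}$. Both forms vanish modulo $q$ at the first column of $\sigma$, so $q$ divides this resultant. Hence given $\mathsf f_0$ and $g$ arise from $\ll Q^\eps$ pairs $(\fn,z)$. There are $\ll e^r$ elements $g$ with $d(w_0,gw_0)\leq r$, so these $g$ contribute $\ll Q^{1+\eps}$ in total.
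\end{proof}

\section{Proof of Proposition \ref{prop:pairs}}
Call the sum $S$, and put $R=R_1R_2$. The number $0<\eta<1/20$ is chosen at the end, and we may assume that $K$ is large.

\subsection{The range $R\leq K^{1-\eta}$}
Here the spacing of Farey fractions suffices, as in \cite[\S6]{LR}. Put $\beta=\alpha_1\bar\alpha_2$, so that $|\beta|\leq4R$. Each $\beta$ arises $\ll K^\eps$ times. By \eqref{theta} we may assume that $\phi+\arg\beta$ is within $K^{\eps-1}$ of $2\pi\Z$.

Write $\beta$ as a positive multiple of a primitive vector $\beta_0\in\cO$. By \eqref{minor}, $|\beta_0|>K^{1/10}$. The directions of the primitive vectors with $|\beta_0|\asymp L$ are $\gg L^{-2}$ apart. So $\ll1+L^2K^{\eps-1}$ of them occur, each with $\ll R/L$ multiples. Summing over dyadic $L$ gives
$$
S\ll K^{1+3\eps}\big(RK^{-1/10}+R^2K^{-1}\big)\ll RK^{1-\eta/2}.
$$

\subsection{The range $R>K^{1-\eta}$}
Now $K^{1/2-2\eta}\leq R_i\leq K^{1/2+\eta}$. Let $\mathbb X=\SL(\R)/\Gamma(B)$, with its invariant probability measure, and let $\SL(\R)$ act diagonally on $\mathbb X^2$. Put
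$$
a_T=\begin{pmatrix}T^{1/2}&0\\0&T^{-1/2}\end{pmatrix},\qquad u_r=\begin{pmatrix}1&r\\0&1\end{pmatrix},\qquad k_\theta=\begin{pmatrix}\cos\theta&\sin\theta\\-\sin\theta&\cos\theta\end{pmatrix}.
$$
We use the following case of \cite[Theorem 1.1]{LMW}.

\begin{lemma}[Lindenstrauss, Mohammadi and Wang]\label{lem:lmw}
There are $A_0\geq1$, $\kappa>0$ and a Sobolev norm $\mathcal S$, depending only on $B$, with the following property. Let $y$ lie in a compact subset of $\mathbb X^2$, let $R_0$ be large in terms of that subset, and let $T\geq R_0^{A_0}$. Then either
$$
\Big|\int_0^1\varphi(a_Tu_ry)\,dr-\int_{\mathbb X^2}\varphi\Big|\leq\mathcal S(\varphi)R_0^{-\kappa}\qquad\text{for all }\varphi\in C_c^\infty(\mathbb X^2),
$$
or $y$ is within $R_0^{A_0}(\log T)^{A_0}/T$ of a periodic orbit of $\SL(\R)$ of volume at most $R_0$.
\end{lemma}

\noindent\textbf{Step 1: $S$ as an integral over an expanding circle.}
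This way of describing directions in a lattice is standard; see \cite{MS}. Let $\Theta_1=\Theta$. Let $\Theta_2$ be formed in the same way from a fixed real function in $C_c^\infty(0,\infty)$ equal to $1$ on $[1,2]$. Then
$$
\Theta(\theta_1-\theta_2)=\frac1{2\pi}\int_0^{2\pi}\Theta_1(\theta_1+\theta)\overline{\Theta_2(\theta_2+\theta)}\,d\theta,
$$
and both $\Theta_i$ have mean zero. Truncate each $\Theta_i$ smoothly to $|\theta|\leq K^{\eta-1}$, which changes it by $O(K^{-A})$. By linearity we may take $V_2$ real.

Identify $z\in\mathbb C$ with the column $(\im z,\re z)^t$, so that $e^{i\theta}$ acts as $k_\theta$. Define $\Psi_i$ on $\R^2$ by
$$
\Psi_i(a_Kz)=K^{-1}V_i(|z|/R_i)\,\Theta_i(\arg z).
$$
On its support the first coordinate is $\ll K^{2\eta}$, and the second lies between $K^{-2\eta}/4$ and $2K^\eta$. By \eqref{theta}, its derivatives of order $k$ are $\ll_k K^{O_k(\eta)}$. Its integral is $O(K^{-A})$.

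The set $\Lambda_{\fb_i}$ consists of the primitive vectors in one class modulo $B\fb_i$. So it equals $c_ig_i\Gamma(B)e_1$, with fixed $c_i>0$ and $g_i\in\SL(\R)$. Define on $\mathbb X$
$$
E_i(g)=\sum_{v\in\Gamma(B)e_1}\Psi_i(c_igv).
$$
Any unimodular lattice has $O(L^2)$ primitive vectors of length at most $L$, when $L\geq1$. Hence $E_i$ and its derivatives of order $k$ are $\ll_k K^{O_k(\eta)}$ on all of $\mathbb X$. Unfolding shows that $\int_{\mathbb X}E_i\ll K^{-A}$. With $x=(k_\phi g_1,g_2)\in\mathbb X^2$ we have
\begin{equation}\label{circle}
S=\frac{K^2}{2\pi}\int_0^{2\pi}(E_1\otimes\overline{E_2})(a_Kk_\theta x)\,d\theta+O(K^{-A}).
\end{equation}

\noindent\textbf{Step 2: removing the cusps.}
Let $\Omega$ be large. Choose a smooth $\chi_\Omega:\mathbb X\to[0,1]$ with derivatives bounded independently of $\Omega$, as follows. It equals $1$ if $g\Z^2$ has no non-zero vector shorter than $1/\Omega$, and it equals $0$ if there is one shorter than $1/(4\Omega)$. The set where $\chi_\Omega\neq1$ has measure $\ll\Omega^{-2}$.

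The same bound holds for the set of $\theta$ with $\chi_\Omega(a_Kk_\theta g_i)\neq1$. Indeed, let $0\neq v\in g_i\Z^2$. Then $|a_Kk_\theta v|<1/\Omega$ forces $|v|\leq2\sqrt K/\Omega$, and confines $\theta$ to a set of measure $\ll(\Omega\sqrt K|v|)^{-1}$. Summing over $v$ gives the claim.

So replacing $E_1\otimes\overline{E_2}$ by $\varphi=\chi_\Omega E_1\otimes\chi_\Omega\overline{E_2}$ changes the integral in \eqref{circle} by $O(K^{C\eta}\Omega^{-2})$. Moreover
$$
\int_{\mathbb X^2}\varphi\ll K^{C\eta}\Omega^{-2}+K^{-A},\qquad\|\varphi\|_{C^1}\ll K^{C\eta},\qquad\mathcal S(\varphi)\ll K^{C\eta}\Omega^C.
$$
Here $C$ is a constant independent of $\eta$.

\smallskip
\noindent\textbf{Step 3: there is no nearby periodic orbit.}
Take $R_0=K^{1/(100A_0)}$ and $K\leq T\leq2K$. Let $y=hx$, with $h$ in a fixed compact subset of $\SL(\R)$. Suppose that the second alternative of Lemma \ref{lem:lmw} holds. Then some $(g_1',g_2')$ within $O(K^{-3/4})$ of $(hk_\phi g_1,hg_2)$ has a periodic orbit of volume at most $R_0$.

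The stabilizer of this point is $g_1'\Gamma(B)g_1'^{-1}\cap g_2'\Gamma(B)g_2'^{-1}$. So $g_2'^{-1}g_1'$ commensurates $\SL(\Z)$, and therefore equals $\mathsf M/\sqrt{\det\mathsf M}$ for a primitive integer matrix $\mathsf M$. The index of $\SL(\Z)\cap\mathsf M^{-1}\SL(\Z)\mathsf M$ in $\SL(\Z)$ is at least $\det\mathsf M$. Hence $\det\mathsf M\ll R_0$, and
$$
k_\phi g_1=g_2\mathsf M/\sqrt{\det\mathsf M}+O(K^{-3/4}).
$$
Put $\alpha_1=c_1g_1e_1\in\fb_1$ and $\alpha_2=c_2g_2\mathsf Me_1\in\fb_2$. The arguments of $e^{i\phi}\alpha_1$ and $\alpha_2$ differ by $O(K^{-3/4})$, and $0<|\alpha_1\alpha_2|\ll R_0^{1/2}$. Thus $\beta=\alpha_1\bar\alpha_2$ contradicts \eqref{minor}. So the first alternative holds for all such $y$ and $T$.

\smallskip
\noindent\textbf{Step 4: conclusion.}
For $0\leq\rho\leq1$ and any $\theta_0$,
$$
\int_{-1}^\rho\varphi(a_Ku_rk_{\theta_0}x)\,dr=(1+\rho)\int_0^1\varphi\big(a_{K(1+\rho)}u_r\,a_{1/(1+\rho)}u_{-1}k_{\theta_0}x\big)\,dr.
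$$
Step 3 applies to the right side. Subtracting the case $\rho=0$, we find
$$
\int_0^\rho\varphi(a_Ku_rk_{\theta_0}x)\,dr=\rho\int_{\mathbb X^2}\varphi+O(\mathcal S(\varphi)R_0^{-\kappa}).
$$
For small $\theta$ we have
$$
a_Kk_\theta=\begin{pmatrix}\cos\theta&0\\-K^{-1}\sin\theta&\sec\theta\end{pmatrix}a_Ku_{\tan\theta},
$$
and the first matrix on the right is within $O(\theta)$ of the identity. Cut the circle into $\lceil\Omega\rceil$ equal arcs, and use the last two formulas on each arc. Together with Step 2 this gives
$$
S\ll K^{2+C\eta}\big(\Omega^{-1}+\Omega^{C+1}R_0^{-\kappa}\big).
$$
Take $\Omega=R_0^{\kappa/(C+2)}=K^{c_0}$, where $c_0>0$ does not depend on $\eta$. Finally choose $\eta$ with $(C+2)\eta\leq c_0$. Then $S\ll K^{2-2\eta}\leq RK^{1-\eta}$, which completes the proof. \qed

\end{document}
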